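\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\CM}{\mathcal M}
\newcommand{\CP}{\mathcal P}
\newcommand{\CG}{\mathcal G}
\newcommand{\CO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\mathsf p}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Brown measure of the sum of two free random variables]{Brown measure of the sum of two arbitrary free random variables in a finite von Neumann algebra}
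\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Brown measure of a sum $x+y$ of $*$-free operators has been described when $y$ is elliptic, $R$-diagonal, or of a few other special types. We describe it for all non-scalar $x$ and $y$, bounded or not.

We prove a variational formula for the Fuglede--Kadison determinant of $x+y-z$. It implies that, apart from two families of pairs for which the Brown measure is singular, the measure consists of finitely many atoms and an absolutely continuous part. The density is locally bounded off a finite set, is real analytic on an open set determined by subordination equations, and vanishes almost everywhere outside that set. We find the mass of every atom.

We also prove Zhong's conjecture that the push-forward map from the circular to the elliptic model is a homeomorphism, and obtain the optimal density bound for the elliptic model.
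\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Brown measure of sums of free random variables}
Let $\phi$ be a faithful normal tracial state on a von Neumann algebra $\CM$. Write $\log^+(\CM)$ for the algebra of affiliated operators $T$ with $\phi(\log^+|T|)<\infty$. The Fuglede--Kadison determinant of such an operator is $\Delta(T)=\exp\phi(\log|T|)$. Its Brown measure $\mu_T$ is the probability measure determined by
\[
\log\Delta(T-z)=\int_\C\log|z-\zeta|\,d\mu_T(\zeta),\qquad z\in\C;
\]
see \cite{Brown,HS07}. It plays the role of the eigenvalue distribution of a non-normal matrix.

For free self-adjoint $x,y$, the measure $\mu_{x+y}$ is a free convolution. Bercovici and Voiculescu \cite{BV98} found its atoms. Belinschi \cite{Bel} proved that, for non-scalar summands, it has no singular continuous part and its density is analytic wherever it is positive and finite.

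For non-normal sums, results of this kind have required special summands. After the examples of Haagerup--Larsen \cite{HL} and Biane--Lehner \cite{BL}, and the work \cite{HZ,HH} on self-adjoint $x$, Zhong \cite{Z} computed $\mu_{x+c_t}$ for an arbitrary $x$ and a circular operator $c_t$. He showed that for an elliptic operator $g_{t,\gamma}$, where $|\gamma|\le t$, the measure $\mu_{x+g_{t,\gamma}}$ is the push-forward of $\mu_{x+c_t}$ under an explicit map $\Phi_{t,\gamma}$. He conjectured that this map is a homeomorphism for $|\gamma|<t$. Belinschi, Yin and Zhong \cite{BYZ} extended the description to unbounded $x$ and triangular elliptic operators, and proved that $\mu_{x+c_t}$ has a density bounded by $1/(\pi t)$.

The closest earlier result is due to Bercovici, Kitagawa and Zhong \cite{BKZ}. For $R$-diagonal $y$ they obtain the Lebesgue decomposition of $\mu_{x+y}$, the positivity of its density, and its atoms. Their proof uses a reduction to scalar free convolution that depends on $R$-diagonality. Lehner, Nica, Szpojankowski and Zhong \cite{LNSZ} treat $x+iy$ for free Poisson $y$ and a class of self-adjoint $x$. They leave open whether the density is positive and whether the boundary of their domain carries mass.

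Here we remove the assumptions on both summands.

\subsection{Statements of the results}
Throughout, $x,y\in\log^+(\CM)$ are $*$-free and neither is a scalar. Put
\[
S_T(\lambda,w)=\log\Delta\big(|\lambda-T|^2+w^2\big),\qquad \lambda\in\C,\ w\ge0,
\]
so that $S_0(\lambda,w)=\log(|\lambda|^2+w^2)$. For $\zeta\in\C$ and $r>0$ define
\[
\mathcal N_T(\zeta,r)=\sup_{\lambda\in\C,\ w>0}\frac{r\,\Delta(|\lambda-T|^2+w^2)}{|\lambda-\zeta|^2+w^2+r^2}.
\]

\begin{thmx}[See Theorem \ref{thm:det}]\label{A}
For every $z\in\C$,
\[
\Delta(x+y-z)^2=\inf_{\zeta\in\C,\ r>0}\mathcal N_x(\zeta,r)\,\mathcal N_y(z-\zeta,r).
\]
\end{thmx}

Call the pair $(x,y)$ \emph{exceptional} if both operators are normal and either their spectra lie on parallel lines, or each spectrum has two points. Let $k(T)$ be the trace of the kernel projection of $T$, and let $\rk T=1-k(T)$. Set $Z=Z_1\cup Z_2$, where
\begin{align*}
Z_1&=\{\alpha+\beta:\ k(x-\alpha)+k(y-\beta)\ge1\},\\
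Z_2&=\{z:\ x\text{ and }z-y\text{ are normal with spectra on one line or circle}\}.
\end{align*}
Let $\Xi$ be the set of $z\notin Z$ for which the system
\begin{equation}\label{system}
\nabla S_x(\lambda_1,w_1)=\nabla S_y(\lambda_2,w_2)=\nabla S_0(\lambda_1+\lambda_2-z,\,w_1+w_2)
\end{equation}
has a solution with $\lambda_1,\lambda_2\in\C$ and $w_1,w_2>0$. The gradients are taken in $\C\times\mathbb R$.

\begin{thmx}[See Section \ref{sec:sum}]\label{B}
If $(x,y)$ is exceptional, then $\mu_{x+y}$ is singular with respect to planar Lebesgue measure. Otherwise $Z$ is finite and the following hold.
\begin{enumerate}
\item On $\C\setminus Z$ the measure $\mu_{x+y}$ has a locally bounded density $\rho$, and its Cauchy transform is locally Lipschitz.
\item The set $\Xi$ is open, and $\rho=0$ almost everywhere outside $\Xi$.
\item For $z\in\Xi$ the solution of \eqref{system} is unique and real analytic in $z$, and
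\[
\rho(z)=\frac1\pi\frac{\partial}{\partial\bar z}\left(\frac{\overline{\lambda_1+\lambda_2-z}}{|\lambda_1+\lambda_2-z|^2+(w_1+w_2)^2}\right).
\]
\item We have $\rho>0$ on $\Xi$, except possibly at one point when both $x$ and $y$ satisfy quadratic equations. Hence the support of $\mu_{x+y}$ is the union of $\overline\Xi$ and the set of atoms.
\end{enumerate}
\end{thmx}

In particular the theorem covers $x+iy$ for all free non-scalar self-adjoint $x,y$, unless both have two-point spectra. That remaining case is computed in \cite{Zhou}; see also \cite{BL}. The proof also applies to products (Corollary \ref{cor:product}).

\begin{thmx}[See Section \ref{sec:atoms}]\label{C}
For all $x,y$ as above, exceptional or not, $\mu_{x+y}(\{z\})$ is the largest of the numbers
\[
k\big((x-\alpha)^n\big)-n\rk(y-\beta),\qquad k\big((y-\beta)^n\big)-n\rk(x-\alpha),
\]
where $\alpha+\beta=z$ and $n=0,1,2,\dots$. In particular, $z$ is an atom if and only if $k(x-\alpha)+k(y-\beta)>1$ for some $\alpha+\beta=z$.
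\end{thmx}

\begin{example}
For normal summands the maximum occurs at $n\le1$, and we get the rule of \cite{BV98}. In general, higher powers matter. If $x^2=0$, $\rk x=1/2$, and $y$ is a projection of trace $r<1/2$, then $\mu_{x+y}(\{0\})=1-2r$. The term $n=1$ gives only $1/2-r$.
\end{example}

\begin{thmx}[See Section \ref{sec:elliptic}]\label{D}
Let $x\in\CM$ be $*$-free from $g_{t,\gamma}$; here $x$ may be a scalar.
\begin{enumerate}
\item If $|\gamma|<t$, then $\Phi_{t,\gamma}$ is a bi-Lipschitz homeomorphism of $\C$, and $\mu_{x+g_{t,\gamma}}$ has a density bounded by $t/(\pi(t^2-|\gamma|^2))$. This bound is attained for $x=0$.
\item If $\gamma=te^{2i\theta}$, then $\mu_{x+g_{t,\gamma}}$ has a bounded density, unless $e^{-i\theta}x$ is the sum of a self-adjoint operator and a scalar. In that case it is supported on a line.
\end{enumerate}
\end{thmx}

\subsection{Discussion of the method}
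As in \cite{BSS,Z}, we start from Hermitian reduction and operator-valued subordination. The system \eqref{system} is the formal boundary value of the subordination equations, a form of the quaternionic addition law of Jarosz and Nowak \cite{JN}. The difficulty is to control the points $z$ at which it has no solution.

To do so, we view $(\lambda,w)$ as a positive $2\times2$ matrix. The regularized potential is then concave in this matrix, and \eqref{system} becomes the optimality condition of a min-max problem. That problem still has an optimizer when \eqref{system} has no solution, as long as $z\notin Z_1$. Strict concavity gives a one-sided bound on the second derivatives of the potential, and subharmonicity supplies the other side.

Variational formulas for determinants are known for matrix-valued semicircular elements, by Mai--Speicher \cite{MS} and Kargin \cite{K}, and for self-adjoint free sums, by Concetti, Belius and Genovese \cite{CBG}. Kargin's formula also combines an inner maximum with a geodesically convex minimum. The convexity that we use is of Kempf--Ness type \cite{KN}. Regularization by an $R$-diagonal Cauchy element is an idea of Haagerup and Schultz \cite{HS09}. Theorem \ref{C} parallels the behavior of Jordan blocks under generic low-rank perturbations \cite{HM}. We make no claim about the convergence of random matrix models.

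Section 2 collects preliminaries. Section 3 proves the determinant formula. Sections 4 and 5 treat the density and the atoms, and Section 6 returns to elliptic operators.

\section{Preliminaries}

\subsection{Determinants and ranks}
We use the following facts from \cite[Section 2]{HS07}. The determinant is multiplicative on $\log^+(\CM)$, is invariant under adjoints, and is monotone on positive operators. If $\Delta(T)>0$, then $T^{-1}\in\log^+(\CM)$. The Brown measure of a triangular operator is the weighted sum of the Brown measures of its diagonal blocks. Applied to the invariant subspace $\ker T^n$, on which $T$ is nilpotent, this gives
\begin{equation}\label{kernelatom}
\mu_T(\{0\})\ge k(T^n).
\end{equation}

Rank is subadditive, and $\rk(TA)=\rk A-\phi(\ker T\wedge\ran A)\le\rk T$, where $\ran$ denotes the range projection. Also $\sum_\alpha k(T-\alpha)\le1$. If $k(x-\alpha)+k(y-\beta)\ge1$, then one term lies in $[1/2,1)$ and the other is at least one minus that term. So there are only finitely many such pairs $(\alpha,\beta)$, and $Z_1$ is finite.

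\begin{lemma}\label{lem:levi}
Let $f(\zeta)$ be a column of elements of $\CM$ depending holomorphically on $\zeta$. Then $\log\Delta(f^*f)$ is subharmonic or identically $-\infty$. Where $h=f^*f$ is invertible in $\CM$,
\[
\partial\bar\partial\log\Delta(h)=\|(1-P)f'h^{-1/2}\|_2^2,\qquad P=fh^{-1}f^*.
\]
\end{lemma}
\begin{proof}
We have $\partial\phi(\log h)=\phi(h^{-1}f^*f')$. Applying $\bar\partial$ gives $\phi(h^{-1}f'^*(1-P)f')$, and $P$ is a projection. In general, append a constant entry $\eps$ to $f$ and let $\eps\downarrow0$.
\end{proof}

\subsection{Hermitian reduction and subordination}
Let $\E=\mathrm{id}\otimes\phi:M_2(\CM)\to M_2(\C)$. Put
\[
X=\begin{bmatrix}0&x\\x^*&0\end{bmatrix},\qquad
\Theta(\lambda,w)=\begin{bmatrix}iw&\lambda\\\bar\lambda&iw\end{bmatrix},\qquad
G_X(\beta)=\E[(\beta-X)^{-1}],
\]
and define $Y$ and $G_Y$ in the same way. For $w>0$ we have, as in \cite[Section 2]{BYZ},
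\begin{equation}\label{GS}
G_X(\Theta(\lambda,w))=\begin{bmatrix}-\frac i2\partial_wS_x&\partial_{\bar\lambda}S_x\\ \partial_\lambda S_x&-\frac i2\partial_wS_x\end{bmatrix},\qquad
\partial_wS_x=2w\,\phi\big((|\lambda-x|^2+w^2)^{-1}\big).
\end{equation}
The subordination theorem (\cite{BMS}, and \cite[Theorem 3.1]{BYZ} for unbounded operators) provides analytic self-maps $\Omega_1,\Omega_2$ of $\{\beta\in M_2(\C):\Im\beta>0\}$ such that
\begin{equation}\label{sub}
G_{X+Y}(\beta)=G_X(\Omega_1(\beta))=G_Y(\Omega_2(\beta))=(\Omega_1(\beta)+\Omega_2(\beta)-\beta)^{-1}.
\end{equation}
The scalar counterpart of \eqref{epsvalue} below appears in \cite[Section 2]{BKZ}.

\begin{proposition}\label{prop:sub}
For $z\in\C$ and $\eps>0$ there are $\lambda_1,\lambda_2\in\C$ and $w_1,w_2>0$ with
\begin{gather}
\nabla S_x(\lambda_1,w_1)=\nabla S_y(\lambda_2,w_2+\eps)=\nabla S_0(\lambda_1+\lambda_2-z,w_1+w_2),\label{epssystem}\\
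S_{x+y}(z,\eps)=S_x(\lambda_1,w_1)+S_y(\lambda_2,w_2+\eps)-S_0(\lambda_1+\lambda_2-z,w_1+w_2).\label{epsvalue}
\end{gather}
\end{proposition}
\begin{proof}
Put $h_X(\Omega)=G_X(\Omega)^{-1}-\Omega$ and $L(\Omega)=G_X(\Omega)^{-1}(\Omega-X)^{-1}-1$. For $\Omega,\Omega'$ with definite imaginary parts, the resolvent identity gives
\begin{equation}\label{hdiff}
h_X(\Omega)-h_X(\Omega')=\E[L(\Omega)(\Omega-\Omega')L(\Omega'^*)^*].
\end{equation}
In particular,
\[
\Im h_X(\Omega)=\E[L(\Omega)(\Im\Omega)L(\Omega)^*]=\E[L(\Omega^*)(\Im\Omega)L(\Omega^*)^*].
\]
For $\Im\Omega>0$ this is positive semidefinite, and it is nonzero because $x$ is not a scalar.

Fix $\beta=\Theta(z,\eps)$. By \eqref{sub}, $\Omega_2=\beta+h_X(\Omega_1)$ and $\Omega_1=\beta+h_Y(\Omega_2)$. Suppose $(\Omega_1',\Omega_2')$ is another solution of these two equations with positive imaginary parts. Let
\[
\delta_j=\|(\Im\Omega_j)^{-1/2}(\Omega_j-\Omega_j')(\Im\Omega'_j)^{-1/2}\|.
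\]
Since $\Im h_X(\Omega_1)=\Im\Omega_2-\eps$, and likewise for the primed solution, \eqref{hdiff} and the Cauchy--Schwarz inequality give $\delta_2\le\theta\delta_1$ with $\theta<1$. By symmetry $\delta_1\le\delta_2$. Hence the solution is unique.

Let $\sigma=\diag(1,-1)$. The involution $\Omega\mapsto-\sigma\Omega^*\sigma$ fixes $\beta$ and commutes with $h_X$ and $h_Y$, so it fixes $\Omega_1$ and $\Omega_2$. Thus $\Omega_1=\left[\begin{smallmatrix}iw&\lambda\\\bar\lambda&iw'\end{smallmatrix}\right]$ with $w,w'>0$. The diagonal entries of $G_X(\Omega_1)$ are $-iw'c$ and $-iwc$, where $c=\phi((|\lambda-x|^2+ww')^{-1})$. They are equal by \eqref{sub} and \eqref{GS}, so $w=w'$. The same argument applies to $\Omega_2$. Therefore
\[
\Omega_1=\Theta(\lambda_1,w_1),\qquad\Omega_2=\Theta(\lambda_2,w_2+\eps),
\]
with $w_1>\eps$ and $w_2>0$. Now \eqref{sub} says that the three gradients in \eqref{epssystem} all equal $\nabla S_{x+y}(z,\eps)$.

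It follows that the two sides of \eqref{epsvalue} have the same derivative in $\eps$. Let $\eps\to\infty$. Then $\eps\nabla S_{x+y}(z,\eps)\to(0,2)$, so
\[
(\lambda_1+\lambda_2-z,\,w_1+w_2)/\eps\to(0,1).
\]
Since $w_1>\eps$, we get $w_1/\eps\to1$ and $w_2/\eps\to0$. Next, $w_1\partial_wS_x(\lambda_1,w_1)\to2$ shows that $|\lambda_1-x|/w_1\to0$ in measure. Hence $\lambda_1/\eps\to0$, and so $\lambda_2/\eps\to0$. Each of the four terms in \eqref{epsvalue} is therefore $2\log\eps+o(1)$, which proves the identity.
\end{proof}

\section{The Fuglede--Kadison determinant and balanced pairs}

In Sections 3 and 4, $a,b\in\log^+(\CM)$ are $*$-free and not scalars. Put $v_a=\left[\begin{smallmatrix}a\\1\end{smallmatrix}\right]$ and $V_a=v_a(1+a^*a)^{-1/2}$. The column $V_a$ has bounded entries and $V_a^*V_a=1$. We study
\[
u(m)=2\log\Delta\big((1,-a)\,m\,v_b\big),\qquad m\in GL_2(\C).
\]
This function is plurisubharmonic, by Lemma \ref{lem:levi} applied to $(1+aa^*)^{-1/2}(1,-a)mV_b$. The sum corresponds to
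\begin{equation}\label{sumcase}
a=x,\quad b=-y,\quad m_z=\begin{bmatrix}1&z\\0&1\end{bmatrix},\qquad u(m_z)=2\log\Delta(x+y-z).
\end{equation}

\subsection{The potential on the cone of positive matrices}
Let $\CP$ and $\CP^\circ$ be the positive semidefinite and the positive definite matrices in $M_2(\C)$. We write $\tr$ for the unnormalized trace and $m^{-*}=(m^*)^{-1}$. For $p\in\CP$ let
\[
B_a(p)=\log\Delta(v_a^*pv_a)=\log\Delta(V_a^*pV_a)+\log\Delta(1+a^*a).
\]
This function is upper semicontinuous and nondecreasing, is real analytic on $\CP^\circ$, and satisfies $B_a(tp)=B_a(p)+\log t$. Moreover,
\[
B_a(\pp(\lambda,w))=S_a(\lambda,w),\qquad\text{where }\ \pp(\lambda,w)=\begin{bmatrix}1&-\lambda\\-\bar\lambda&|\lambda|^2+w^2\end{bmatrix}.
\]
For $\Lambda\in\CP^\circ$ define
\begin{equation}\label{defC}
C_a(\Lambda)=\max_{p\in\CP}\big[B_a(p)-\tr(\Lambda p)+1\big]=\max\{B_a(p):p\in\CP,\ \tr(\Lambda p)=1\}.
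\end{equation}
By homogeneity, the two problems have the same maximizers. If $\Lambda^{-1}=\pp(\zeta,r)/r$, then $\det\Lambda=1$ and
\[
\tr(\Lambda\pp(\lambda,w))=(|\lambda-\zeta|^2+w^2+r^2)/r.
\]
Since $B_a$ is monotone, restricting to definite $p$ does not change the supremum. Thus
\begin{equation}\label{CN}
C_a(\Lambda)=\log\mathcal N_a(\zeta,r).
\end{equation}

For Hermitian $H\in M_2(\C)$ put $|H|_a=\|V_a^*HV_a\|_2$. By a \emph{geodesic} we mean a curve $t\mapsto(g^*e^{tH}g)^{-1}$ with $g\in GL_2(\C)$. Any two points of $\CP^\circ$ lie on a geodesic, and $\log\det$ is affine along geodesics.

\begin{lemma}\label{lem:convex}
\leavevmode
\begin{enumerate}
\item The function $B_a(p)+|p|_a^2/(2R^2)$ is concave on $\{0\le p\le R\}$.
\item The function $C_a$ is locally Lipschitz and convex along geodesics, and
\[
B_a(\Lambda^{-1})-\log2\le C_a(\Lambda)\le B_a(\Lambda^{-1}).
\]
\end{enumerate}
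\end{lemma}
\begin{proof}
(1) At $p\in\CP^\circ$ put $h=V_a^*pV_a\le R$. The second derivative of $B_a$ in the direction $H$ is
\[
-\|h^{-1/2}V_a^*HV_ah^{-1/2}\|_2^2\le-|H|_a^2/R^2.
\]
For singular $p$, use $B_a(p+\eps)\downarrow B_a(p)$.

(2) If $\Lambda\le t\Lambda'$, then $C_a(\Lambda')\le C_a(\Lambda)+\log t$. This gives the Lipschitz property. For the two bounds, note that $p=\Lambda^{-1}/2$ satisfies $\tr(\Lambda p)=1$, and that every $p\in\CP$ satisfying this constraint obeys $p\le\Lambda^{-1}$. Finally,
\[
C_a\big((g^*e^{2(\Re\zeta)H}g)^{-1}\big)=\max_{p\in\CP,\ \tr p=1}B_a\big(g^*e^{\bar\zeta H}p\,e^{\zeta H}g\big).
\]
By Lemma \ref{lem:levi}, this continuous function of $\zeta$ is a supremum of subharmonic functions. It is therefore subharmonic. Since it depends only on $\Re\zeta$, it is convex.
\end{proof}

\subsection{Balanced pairs}
Write $B_b^m(q)=B_b(m^*qm)$ and $C_b^m(\Lambda)=C_b(m^{-1}\Lambda m^{-*})$. Then $B_b^m$ and $C_b^m$ are related as in \eqref{defC}. Define
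\[
E(\Lambda,m)=C_a(\Lambda)+C_b^m(\Lambda)+\log\det\Lambda.
\]
As a function of $\Lambda$, it is invariant under scaling and convex along geodesics.

\begin{definition}
A pair $p,q\in\CP$ is \emph{balanced} at $m$ if $s=p+q$ is invertible and, for $\Lambda=s^{-1}$, the matrices $p$ and $q$ are maximizers for $C_a(\Lambda)$ and $C_b^m(\Lambda)$ respectively. We then put $\Pi=\Lambda q$.
\end{definition}

For a balanced pair $\tr\Pi=1$, so $\det(1-\Pi)=\det\Pi$. Hence $\det p=\det q$. The next lemma does not use freeness.

\begin{lemma}\label{lem:balanced}
\leavevmode
\begin{enumerate}
\item A matrix $\Lambda$ minimizes $E(\cdot,m)$ if and only if $\Lambda^{-1}=p+q$ for a balanced pair $(p,q)$. The minimum is then
\[
\Psi(p,q):=B_a(p)+B_b^m(q)-\log\det(p+q).
\]
\item In the case \eqref{sumcase}, let $p=\pp(\lambda_1,w_1)/w_1$ and $q=\pp(z-\lambda_2,w_2)/w_2$ with $w_1,w_2>0$. Then
\begin{equation}\label{Psi}
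\Psi(p,q)=S_x(\lambda_1,w_1)+S_y(\lambda_2,w_2)-S_0(\lambda_1+\lambda_2-z,w_1+w_2),
\end{equation}
and $(p,q)$ is balanced if and only if \eqref{system} holds. Up to a common scalar factor, every balanced pair of invertible matrices has this form.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $(p,q)$ be balanced and $s=p+q$. For every $\Lambda'$,
\[
E(\Lambda',m)\ge B_a(p)+B_b^m(q)+2-\tr(\Lambda's)+\log\det\Lambda'.
\]
Equality holds at $\Lambda'=s^{-1}$, which is a critical point of the right side. Geodesic convexity shows that $s^{-1}$ is a global minimizer.

Conversely, let $\Lambda$ be a minimizer. Let $K_a$ and $K_b$ be the sets of maximizers for $C_a(\Lambda)$ and $C_b^m(\Lambda)$. They are compact and convex. By compactness and upper semicontinuity, the right derivative of $t\mapsto E(\Lambda+tH,m)$ at $0$ is
\[
\tr(H\Lambda^{-1})-\min_{s\in K_a+K_b}\tr(Hs).
\]
This is nonnegative for every Hermitian $H$. By the separation theorem, $\Lambda^{-1}\in K_a+K_b$.

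(2) Formula \eqref{Psi} follows from
\[
\det(p+q)=\big(|\lambda_1+\lambda_2-z|^2+(w_1+w_2)^2\big)/(w_1w_2).
\]
By concavity, an invertible pair is balanced exactly when it is a critical point of $\Psi$. If $\det p=\det q$, then $\det(tp+t'q)$ is a symmetric quadratic form in $(t,t')$. So the derivatives of $\Psi(tp,t'q)$ in $t$ and $t'$ vanish at $t=t'=1$. The remaining derivatives of $\Psi$ are those of \eqref{Psi}, and their vanishing is \eqref{system}. The last claim follows from $\det p=\det q$.
\end{proof}

We record how these objects behave under M\"obius transformations. For almost every $g\in SL_2(\C)$, the operator $d=g_{21}a+g_{22}$ has $\Delta(d)>0$. Then $g\cdot a=(g_{11}a+g_{12})d^{-1}$ is a non-scalar element of $\log^+(\CM)$ affiliated with $W^*(a)$, and
\[
v_{g\cdot a}=gv_ad^{-1},\qquad(1,-g\cdot a)=d^{-1}(1,-a)g^{-1}.
\]
Take such matrices $g$ for $a$ and $g'$ for $b$. The substitution
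\begin{equation}\label{mobius}
(a,b,m,p,q)\longmapsto\big(g\cdot a,\ g'\cdot b,\ gmg'^{-1},\ g^{-*}pg^{-1},\ g^{-*}qg^{-1}\big)
\end{equation}
preserves freeness and balanced pairs. It changes $u$ and $\inf_\Lambda E$ by the same additive constant, which does not depend on $m$.

\subsection{The determinant formula}

\begin{theorem}\label{thm:det}
For every $m\in GL_2(\C)$ we have $u(m)=\inf_{\Lambda\in\CP^\circ}E(\Lambda,m)$.
\end{theorem}
\begin{proof}
Both sides change by $\log|t|^2$ under $m\mapsto tm$, so assume $\det m=1$. Applying \eqref{mobius} with generic $g$ and $g'=gm$, we may assume $m=1$. Write $a=x$ and $b=-y$.

After enlarging $\CM$, choose an $R$-diagonal operator $R$, $*$-free from $y$, such that the symmetrized law $\tilde\mu_{|R|}$ of $|R|$ is the standard Cauchy law. Put $y_\eps=y+\eps R\in\log^+(\CM)$. Then
\[
\tilde\mu_{|\lambda-y_\eps|}=\tilde\mu_{|\lambda-y|}\boxplus\tilde\mu_{|\eps R|};
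\]
see \cite[Section 3]{HS07} and \cite[Section 3]{BKZ}. Free and classical convolution with a Cauchy law coincide \cite{BV93}. Hence
\[
S_{y_\eps}(\lambda,w)=S_y(\lambda,w+\eps),\qquad w\ge0.
\]
So \eqref{epssystem} is the system \eqref{system} for the pair $(x,y_\eps)$. By Lemma \ref{lem:balanced} and \eqref{epsvalue},
\[
S_{x+y}(0,\eps)=\inf_\Lambda\big[C_x(\Lambda)+C_{-y_\eps}(\Lambda)+\log\det\Lambda\big].
\]
As $\eps\downarrow0$, the left side decreases to $u(1)$. The upper semicontinuous functions $B_{-y_\eps}$ decrease to $B_{-y}$ on $\CP$, so their maxima over any compact set converge. Thus $C_{-y_\eps}\downarrow C_{-y}$. The infima over $\eps$ and $\Lambda$ commute, and the result follows.
\end{proof}

Theorem \ref{A} is the case \eqref{sumcase}, in view of \eqref{CN}. We next ask when the infimum is attained. Let $\Sigma_1$ be the set of $m$ such that
\[
k(\ell v_a)+k(\ell mv_b)\ge1\qquad\text{for some nonzero row vector }\ell\in\C^2.
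\]
It is closed, because $k(\ell v_a)=k(\ell V_a)$ and $k$ is upper semicontinuous in norm.

\begin{lemma}\label{lem:growth}
Suppose that $m_i\to m$, that $s_i\in\CP^\circ$ with $\det s_i=1$ and $c_i=\|s_i\|\to\infty$, and that $s_i/c_i\to\ell^*\ell$. If $k(\ell v_a)+k(\ell mv_b)<1$, then $B_a(s_i)+B_b^{m_i}(s_i)\to+\infty$.

Consequently, balanced pairs exist at every $m\notin\Sigma_1$. Those with $\det(p+q)=1$ stay bounded as $m$ ranges over a compact set disjoint from $\Sigma_1$.
\end{lemma}
\begin{proof}
The operators $h_i=V_b^*m_i^*s_im_iV_b/c_i$ converge in norm to $|\ell mV_b|^2$, and they are bounded below by a constant times $c_i^{-2}$. For $0<\eta<1$,
\[
\phi(\log h_i)\ge\log\eta-2\mu_{h_i}([0,\eta])\log c_i-O(1).
\]
Letting $i\to\infty$ and then $\eta\to0$ gives
\[
\liminf B_b^{m_i}(s_i)/\log c_i\ge1-2k(\ell mv_b).
\]
The same estimate holds for $a$, which proves the first claim. By Lemma \ref{lem:convex}(2), $E(\Lambda,m)$ then tends to $+\infty$ as $\Lambda\to\infty$ with $\det\Lambda=1$, locally uniformly in $m\notin\Sigma_1$. Now apply Lemma \ref{lem:balanced}(1).
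\end{proof}

\section{Brown measure of addition with an arbitrary operator}

Let $\Sigma_2$ be the closed set of $m$ for which the quadratic form
\[
Q_m(H)=|H|_a^2+|m^*Hm|_b^2
\]
on Hermitian matrices is degenerate. Put $\CG=GL_2(\C)\setminus(\Sigma_1\cup\Sigma_2)$.

\subsection{Bounded second derivatives}

\begin{theorem}\label{thm:C11}
The function $u$ is locally $C^{1,1}$ on $\CG$. For any balanced pair at $m\in\CG$ and any $\xi\in M_2(\C)$,
\begin{equation}\label{gradient}
du(m)[\xi m]=2\Re\tr(\xi\Pi).
\end{equation}
In particular, $\Pi=\Pi(m)$ does not depend on the choice of the pair and is locally Lipschitz in $m$.
\end{theorem}
\begin{proof}
Let $m$ range over a compact subset of $\CG$; the constants $c,C>0$ depend only on this set. Choose a balanced pair with $\det s=1$. By Lemma \ref{lem:growth}, $p$, $q$ and $\Lambda$ are bounded. Let $\xi$ be small and put $W=-(\xi\Lambda+\Lambda\xi^*)$.

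The form $Q_m$ is uniformly positive definite. Represent the functional $H\mapsto\tr(WH)$ by the inner product associated with $Q_m$, and split this inner product into its two summands. We obtain Hermitian matrices $Y_a,Y_b$ with $W=Y_b-Y_a$ and
\[
|\tr(Y_aH)|\le C|\xi|\,|H|_a,\qquad|\tr(Y_bH)|\le C|\xi|\,|m^*Hm|_b
\]
for all Hermitian $H$.

Let $p'$ be a maximizer for $C_a(\Lambda+Y_a)$. It is bounded. Since $p$ is a maximizer for $C_a(\Lambda)$, Lemma \ref{lem:convex}(1) gives
\[
B_a(p')-\tr(\Lambda p')+1\le C_a(\Lambda)-c|p'-p|_a^2.
\]
Hence
\begin{align*}
C_a(\Lambda+Y_a)&\le C_a(\Lambda)-\tr(Y_ap)+C|\xi|\,|p'-p|_a-c|p'-p|_a^2\\
&\le C_a(\Lambda)-\tr(Y_ap)+C|\xi|^2.
\end{align*}
In the same way, $C_b^m(\Lambda+Y_b)\le C_b^m(\Lambda)-\tr(Y_bq)+C|\xi|^2$.

Put $m'=(1+\xi)m$. We have
\[
(1+\xi)^{-1}(\Lambda+Y_a)(1+\xi)^{-*}=\Lambda+Y_b+O(|\xi|^2),
\]
so $C_b^{m'}(\Lambda+Y_a)=C_b^m(\Lambda+Y_b)+O(|\xi|^2)$. Also $\log\det(\Lambda+Y_a)\le\log\det\Lambda+\tr(Y_as)$. Adding these estimates and using Theorem \ref{thm:det}, we find
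\[
u(m')\le E(\Lambda+Y_a,m')\le u(m)-\tr(Wq)+C|\xi|^2=u(m)+2\Re\tr(\xi\Pi)+C|\xi|^2.
\]

Thus $u$ is finite and locally semiconcave: its distributional Hessian on $\C^4=\mathbb R^8$ satisfies $D^2u\le C$ locally. Since $u$ is subharmonic, the trace of $D^2u$ is nonnegative, and so $D^2u\ge-7C$. Therefore $u$ is locally $C^{1,1}$. The last display then identifies its derivative.
\end{proof}

\subsection{The density where the pair is invertible}
Let $\CO=\{m\in\CG:\det\Pi(m)\ne0\}$. This is an open set, and it consists of those $m\in\CG$ whose balanced pairs are invertible.

\begin{proposition}\label{prop:inside}
For $m\in\CO$ the balanced pair with $\det(p+q)=1$ is unique. This pair and $u$ are real analytic on $\CO$.

Let $m(\zeta)$ be a holomorphic curve with $m(0)=m\in\CO$ and $m'(0)=\xi m$. Then $\partial\bar\partial\,u(m(\zeta))>0$ at $\zeta=0$, unless some $Y\in M_2(\C)$ satisfies
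\begin{equation}\label{null}
(1,-a)Yv_a=0,\qquad(1,-b)\,m^{-1}(Y+\xi)m\,v_b=0.
\end{equation}
\end{proposition}
\begin{proof}
Fix a balanced pair $(p,q)$ at $m$ with $s=p+q$ and $\det s=1$. For $(s',m')$ near $(s,m)$ let
\[
F(s',m')=\max_{0\le p'\le s'}\big[B_a(p')+B_b^{m'}(s'-p')\big]-\log\det s'.
\]
The bracket is concave in $p'$. At $(s,m)$ it has the interior critical point $p$, where its Hessian is negative definite because $m\notin\Sigma_2$. So $F$ and the maximizer are real analytic near $(s,m)$. The function $F$ is invariant under scaling of $s'$. Its critical points in $s'$ correspond to the critical points of $\Psi$, that is, to balanced pairs.

Let $g=g(\zeta)$ be holomorphic with $g(0)=1$ and $g'(0)=Y$. Testing with $p'=g^*pg$ gives
\[
F(g^*sg,m(\zeta))\ge B_a(g^*pg)+B_b^{m(\zeta)}(g^*qg)-\log|\det g|^2,
\]
with equality at $\zeta=0$. Apply Lemma \ref{lem:levi} to $p^{1/2}gV_a$ and to $q^{1/2}gm(\zeta)V_b$. At $\zeta=0$, the Laplacian of the right side is positive unless $YV_a\in V_a\CM$ and $(Y+\xi)mV_b\in mV_b\CM$. Since $(1,-a)v_a=0$ and $(1,-b)v_b=0$, these two conditions imply \eqref{null}. Therefore
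\begin{equation}\label{levipos}
\partial\bar\partial F(g^*sg,m(\zeta))\big|_{\zeta=0}>0\quad\text{unless \eqref{null} holds.}
\end{equation}

First take $m(\zeta)\equiv m$ and $g=e^{\zeta Y}$ with $Y=s^{-1}H$, where $H$ is Hermitian and not a multiple of $s$. Then $g^*sg=se^{2(\Re\zeta)Y}$. Since $s$ is a critical point, the left side of \eqref{levipos} is the Hessian of $F(\cdot,m)$ in the direction $H$.

The matrix $Y$ has two distinct eigenvalues; let $\ell_1,\ell_2$ be left eigenvectors. The quadratic polynomial $(1,-a)Yv_a$ in $a$ is a nonzero multiple of $(\ell_1v_a)(\ell_2v_a)$, as one sees by subtracting an eigenvalue from $Y$. Hence \eqref{null} with $\xi=0$ would give
\[
k(\ell_1v_a)+k(\ell_2v_a)\ge1,\qquad k(\ell_1mv_b)+k(\ell_2mv_b)\ge1.
\]
Adding these inequalities, we would get $m\in\Sigma_1$, a contradiction. So $s$ is a nondegenerate critical point of $F(\cdot,m)$ on $\{\det s'=1\}$. The implicit function theorem yields an analytic branch $s(m')$ of critical points, and $u(m')=F(s(m'),m')$ by Lemma \ref{lem:balanced}(1) and Theorem \ref{thm:det}.

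If $E(\cdot,m)$ had a second minimizer of determinant one, the geodesic joining it to $s^{-1}$ would consist of minimizers $s_t^{-1}$. The pairs $(s_t(1-\Pi),s_t\Pi)$ would be balanced, so $s$ would not be an isolated critical point. This proves uniqueness, because $q=s\Pi$.

Finally, for the given curve take $g=1+\zeta Y$ with $Y=s^{-1}\partial_\zeta s(m(\zeta))|_{\zeta=0}$. Then $g^*sg=s(m(\zeta))+O(|\zeta|^2)$. Since $s(m(\zeta))$ is critical,
\[
F(g^*sg,m(\zeta))=u(m(\zeta))+O(|\zeta|^4).
\]
The last assertion now follows from \eqref{levipos}.
\end{proof}

\subsection{The complement carries no mass}
The equations \eqref{outer} below are the ones used by Lehner \cite{Leh} to locate resolvent points of a free sum. Here we need them on a set that may meet the spectrum and have empty interior.

\begin{proposition}\label{prop:outside}
Let $z\mapsto m_z$ be a holomorphic map from an open subset of $\C$ to $\CG$, and let $\Gamma=\{z:m_z\notin\CO\}$. Then $\partial\bar\partial\,u(m_z)=0$ for almost every $z\in\Gamma$.
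\end{proposition}
\begin{proof}
For $z\in\Gamma$, the matrices $p$ and $q$ have rank one. Their row spaces are those of $1-\Pi$ and $\Pi$. We work near a point of $\Gamma$. After a substitution \eqref{mobius}, we may assume that these spaces are spanned by
\[
\ell=(1,-\lambda),\qquad\ell'=(1,-\lambda')m_z^{-1}.
\]
By Theorem \ref{thm:C11}, $\boldsymbol\lambda=(\lambda,\lambda')$ is a Lipschitz function of $z\in\Gamma$.

Write $p=c\,\ell^*\ell$ and $q=c'\ell'^*\ell'$, and let $M$ be the matrix with rows $\ell,\ell'$. Then
\[
\Lambda=M^{-1}\diag(1/c,1/c')M^{-*},\qquad\Pi=M^{-1}\diag(0,1)M.
\]
Let $\kappa(z,\lambda,\lambda')$ be a local branch of $\log\det M$; it is holomorphic in three variables. Using $d\kappa=\tr(M^{-1}dM)$ and \eqref{gradient}, we obtain
\begin{equation}\label{kappa}
\partial_z\big(u(m_z)\big)=-\kappa_z,\qquad c\,(0,-1)\Lambda\ell^*=\kappa_\lambda.
\end{equation}

Compare the maximizer $p=c\,\pp(\lambda,0)$ with $c\,\pp(\lambda+\delta,w)$ in \eqref{defC}. This gives
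\begin{equation}\label{test}
S_a(\lambda+\delta,w)-S_a(\lambda,0)\le2\Re(\delta\kappa_\lambda)+c\Lambda_{22}(|\delta|^2+w^2),
\end{equation}
where $S_a(\lambda,0)$ is finite. Put $\delta=0$, divide by $w^2$, and let $w\downarrow0$. We find that $R_z=(\lambda-a)^{-1}$ lies in $L^2(\CM)$ with $\|R_z\|_2^2\le c\Lambda_{22}$. This bound is locally uniform by Lemma \ref{lem:growth}.

Now put $w=0$. The left side of \eqref{test} is the subharmonic function $\log\Delta(|1+\delta R_z|^2)$ of $\delta$, which vanishes at $0$. By Jensen's inequality it is also at most $2\Re(\delta\phi(R_z))+O(|\delta|^2)$. If $\phi(R_z)\ne\kappa_\lambda$, the smaller of the two upper bounds would have negative mean on small circles. This would contradict the submean inequality. The same reasoning applies to $b$, and so
\begin{equation}\label{outer}
\phi\big((\lambda-a)^{-1}\big)=\kappa_\lambda,\qquad\phi\big((\lambda'-b)^{-1}\big)=\kappa_{\lambda'}\qquad\text{on }\Gamma.
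\end{equation}

Let $z'\to z$ within $\Gamma$. Then $R_{z'}-R_z=-(\lambda(z')-\lambda(z))R_{z'}R_z$ tends to $0$ in $L^1$ and is bounded in $L^2$. Hence it tends to $0$ weakly in $L^2$, and
\[
\phi(R_{z'})-\phi(R_z)=-(\lambda(z')-\lambda(z))\big(\phi(R_z^2)+o(1)\big).
\]
The analogous expansion holds for $b$.

Almost every $z\in\Gamma$ is a density point of $\Gamma$ at which $\partial_z(u(m_z))$ and a Lipschitz extension of $\boldsymbol\lambda$ are differentiable. At such a point we may differentiate \eqref{outer}. With
\[
A=-\diag\big(\phi((\lambda-a)^{-2}),\,\phi((\lambda'-b)^{-2})\big)-\nabla^2_{\boldsymbol\lambda}\kappa,\qquad\eta=\nabla_{\boldsymbol\lambda}\kappa_z,
\]
the result is $A\,\partial\boldsymbol\lambda=\eta$ and $A\,\bar\partial\boldsymbol\lambda=0$. The matrix $A$ is complex symmetric. Differentiating the first identity in \eqref{kappa}, we conclude that
\[
\bar\partial\partial\,u(m_z)=-\eta^T\bar\partial\boldsymbol\lambda=-(\partial\boldsymbol\lambda)^TA\,\bar\partial\boldsymbol\lambda=0.\qedhere
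\]
\end{proof}

\subsection{Sums and products}\label{sec:sum}
For a nonzero Hermitian $H$, the equation $|H|_a=0$ reads
\[
H_{11}a^*a+H_{12}a^*+H_{21}a+H_{22}=0.
\]
If $H_{11}\ne0$, it says that a translate of $a$ is a multiple of an isometry, and isometries in $\CM$ are unitary. If $H_{11}=0$, it says that a nonzero multiple of $a$ has scalar real part. So $|H|_a=0$ exactly when $a$ is normal with spectrum on the circle or line defined by $H$.

\begin{proof}[Proof of Theorem \ref{B}]
If $x$ and $y$ are normal with spectra on parallel lines, then $x+y$ is normal with spectrum on a line. If both are normal with two-point spectra, translate them so that $x=\alpha s_1$ and $y=\beta s_2$ with self-adjoint unitaries $s_1,s_2$. Then
\[
(x+y)^2=\alpha^2+\beta^2+\alpha\beta(s_1s_2+s_2s_1)
\]
has spectrum in a segment. In both cases the spectrum of $x+y$ has area zero.

Assume now that the pair is not exceptional, and use \eqref{sumcase}. Then $m_z\in\Sigma_j$ exactly when $z\in Z_j$, for $j=1,2$. We already know that $Z_1$ is finite. If $Z_2\ne\emptyset$, one of the two spectra has at least three points, and by symmetry we may take it to be that of $x$. It lies on a unique line or circle $\mathcal C$. This is a circle, since the pair is not exceptional. For two distinct points $\beta_1,\beta_2$ of the spectrum of $y$, we have $Z_2\subset(\beta_1+\mathcal C)\cap(\beta_2+\mathcal C)$. So $Z_2$ has at most two points.

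Since $\mu_{x+y}=\frac1\pi\partial\bar\partial\,u(m_z)$, Theorem \ref{thm:C11} gives (1). By Lemma \ref{lem:balanced}(2), $\Xi=\{z:m_z\in\CO\}$, so Proposition \ref{prop:outside} gives (2). Uniqueness and analyticity in (3) come from Proposition \ref{prop:inside}. On $\Xi$, the value $u(m_z)$ is the critical value of \eqref{Psi}. Its derivative in $z$ is therefore the partial derivative of \eqref{Psi} in $z$, which yields the formula for $\rho$.

For (4) we have $\xi=\left[\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right]$. Put $f(\zeta)=Y_{12}+(Y_{11}-Y_{22})\zeta-Y_{21}\zeta^2$. Then \eqref{null} reads
\[
f(x)=0,\qquad f(z-y)+1=0.
\]
As $x$ is not a scalar, $f$ must have degree two. So $f$ and $f+1$ are multiples of the minimal polynomials of $x$ and $z-y$. Their roots have the same sum, and this determines $z$.
\end{proof}

\begin{corollary}\label{cor:product}
Suppose that at least one of $x,y$ is not a normal operator with spectrum on a line or circle. Then, off a finite set, $\mu_{xy}$ has a locally bounded density. This density is real analytic on an open set and vanishes almost everywhere outside that set.
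\end{corollary}
\begin{proof}
Take $a=x$, $b=y$ and $m_z=\left[\begin{smallmatrix}0&z\\1&0\end{smallmatrix}\right]$ for $z\ne0$, so that $u(m_z)=2\log\Delta(z-xy)$. The hypothesis makes $\Sigma_2$ empty. If $m_z\in\Sigma_1$, then $z=\alpha\beta$ with $k(x-\alpha)+k(y-\beta)\ge1$, which leaves finitely many $z$. Apply Theorem \ref{thm:C11} and Propositions \ref{prop:inside} and \ref{prop:outside}.
\end{proof}

\section{Atoms of the Brown measure}\label{sec:atoms}

For $j\ge1$ put
\[
d_j(T)=k(T^j)-k(T^{j-1})=\phi(\ker T\wedge\ran T^{j-1}).
\]
These numbers are nonincreasing in $j$, and their sum is at most $1$. Also put
\[
\nu_T(\lambda,w)=\tfrac w2\,\partial_wS_T(\lambda,w)=w^2\phi\big((|\lambda-T|^2+w^2)^{-1}\big),
\]
which is nondecreasing in $w$.

\begin{lemma}\label{lem:jordan}
If $\lambda_i\to0$, $w_i\to0$ and $w_i=o(|\lambda_i|^{j-1})$, then $\limsup\nu_T(\lambda_i,w_i)\le d_j(T)$.
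\end{lemma}
\begin{proof}
Fix $K>0$ and let $e_i$ be the spectral projection of $|\lambda_i-T|$ for $[0,Kw_i]$. Then
\[
\nu_T(\lambda_i,w_i)\le\phi(e_i)+K^{-2},\qquad\|(\lambda_i-T)e_i\|\le Kw_i.
\]
In particular $Te_i\to0$ in norm. Let $f=1-\ran T^{j-1}$. Since $fT^{j-1}=0$,
\[
fe_i=f\Big(\sum_{l=0}^{j-2}\lambda_i^lT^{j-2-l}\Big)\lambda_i^{1-j}(\lambda_i-T)e_i,
\]
and this tends to $0$ in measure. Thus $De_i\to0$ in measure, where $D=T^*T+f$. For $\eta>0$ it follows that $1_{(\eta,\infty)}(D)e_i\to0$ in measure, hence in $L^2$. Therefore $\limsup\phi(e_i)\le\phi(1_{[0,\eta]}(D))$. Let $\eta\to0$ and $K\to\infty$, and note that $k(D)=d_j(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By translation we may take $z=0$. The operator
\[
(x+y)^n-x^n=\sum_{l=0}^{n-1}(x+y)^l\,y\,x^{n-1-l}
\]
has rank at most $n\rk y$. By \eqref{kernelatom}, $\mu_{x+y}(\{0\})\ge k(x^n)-n\rk y$. We may replace $(x,y)$ by $(x-\alpha,y+\alpha)$, and we may exchange the two operators. This proves the lower bound.

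For the upper bound, choose $z_i\to0$ outside $Z_1\cup\{0\}$, and put $r_i=|z_i|$. The definition of the Brown measure gives
\begin{equation}\label{atomupper}
2\log\Delta(x+y-z_i)\le2\mu_{x+y}(\{0\})\log r_i+O(1).
\end{equation}
Define
\[
f_i(\lambda,w)=S_x(\lambda,w)+S_y(z_i-\lambda,w)-2\log w.
\]
This is $B_x(s)+B_{z_i-y}(s)$ for $s=\pp(\lambda,w)/w$. By Theorem \ref{thm:det}, Lemma \ref{lem:convex}(2) and Lemma \ref{lem:growth}, there are $\lambda_i\in\C$ and $w_i>0$ with
\begin{equation}\label{atomlower}
2\log\Delta(x+y-z_i)\ge f_i(\lambda_i,w_i)-\log4.
\end{equation}
If the right side is bounded below along a subsequence, then $0$ is not an atom and we are done.

Otherwise $s_i=\pp(\lambda_i,w_i)/w_i$ is unbounded, and we may assume $s_i/\|s_i\|\to\ell^*\ell$. Lemma \ref{lem:growth} excludes multiples of $\ell=(0,1)$. Hence $w_i\to0$ and $\lambda_i$ converges to some $\alpha\in\C$. Replacing $(x,y)$ by $(x-\alpha,y+\alpha)$, we may assume $\alpha=0$. One of $|\lambda_i|$ and $|z_i-\lambda_i|$ is at least $r_i/2$. By symmetry, and passing to a subsequence, assume $|\lambda_i|\ge r_i/2$.

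The numbers $f_i(\lambda_i,1)$ are bounded. Integrating $\partial_wf_i$ and substituting $w=r_i^\sigma$, we obtain
\[
f_i(\lambda_i,1)-f_i(\lambda_i,w_i)\le2|\log r_i|\int_0^\infty\big(\nu_x(\lambda_i,r_i^\sigma)+\nu_y(z_i-\lambda_i,r_i^\sigma)-1\big)_+\,d\sigma.
\]
For $\sigma>j-1$ we have $r_i^\sigma=o(|\lambda_i|^{j-1})$. Apply Lemma \ref{lem:jordan} to $x$ with this $j$, and to $y$ with $j=1$. The upper limit of the expression in parentheses is then at most $d_j(x)-\rk y$.

Since $\rk y>0$, this number is negative for some $j=J$. By monotonicity in $\sigma$, the integrand vanishes on $[J,\infty)$ for all large $i$. It is also bounded by $1$. By Fatou's lemma, the upper limit of the integral is at most
\[
\sum_{j\ge1}\big(d_j(x)-\rk y\big)_+=\max_{n\ge0}\big[k(x^n)-n\rk y\big].
\]
Comparing \eqref{atomupper} with \eqref{atomlower} proves the upper bound. The criterion for an atom follows from $k(T^n)\le nk(T)$.
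\end{proof}

\section{Addition with an elliptic operator}\label{sec:elliptic}

Recall that $g_{t,\gamma}=e^{i\theta}(s_1+is_2)$, where $\gamma=|\gamma|e^{2i\theta}$ and $s_1,s_2$ are free centered semicircular operators of variances $(t\pm|\gamma|)/2$. Let $G$ be the Cauchy transform of $\mu_{x+c_t}$, and let $G_\eps(\lambda)=\partial_\lambda S_{x+c_t}(\lambda,\eps)$. We use three results of \cite[Section 5]{Z}:
\begin{enumerate}
\item[(i)] $G_\eps\to G$ pointwise as $\eps\downarrow0$;
\item[(ii)] $\lambda\mapsto\lambda+\gamma G_\eps(\lambda)$ is injective whenever $\eps>0$ and $|\gamma|\le t$;
\item[(iii)] $\mu_{x+g_{t,\gamma}}$ is the push-forward of $\mu_{x+c_t}$ under $\Phi_{t,\gamma}=\mathrm{id}+\gamma G$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{D}]
(1) Suppose that $|G_\eps(\lambda)-G_\eps(\lambda')|\ge|\lambda-\lambda'|/t$ for some $\lambda\ne\lambda'$. Then
\[
\gamma'=-\frac{\lambda-\lambda'}{G_\eps(\lambda)-G_\eps(\lambda')}
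\]
satisfies $|\gamma'|\le t$ and contradicts (ii). So by (i), $G$ is Lipschitz with constant $1/t$. For $\tau=|\gamma|/t<1$ we get
\[
(1-\tau)|\lambda-\lambda'|\le|\Phi_{t,\gamma}(\lambda)-\Phi_{t,\gamma}(\lambda')|\le(1+\tau)|\lambda-\lambda'|.
\]
The map $\Phi_{t,\gamma}$ is onto by the contraction principle.

The density of $\mu_{x+c_t}$ is $\bar\partial G/\pi$. Put $\beta=t\,\bar\partial G\in[0,1]$. The Lipschitz bound gives $t|\partial G|\le1-\beta$ almost everywhere. Hence the Jacobian of $\Phi_{t,\gamma}$ satisfies
\[
|1+\gamma\partial G|^2-\tau^2\beta^2\ge(1-\tau+\tau\beta)^2-\tau^2\beta^2=(1-\tau)(1-\tau+2\tau\beta)\ge(1-\tau^2)\beta.
\]
By (iii) and a change of variables, the density of $\mu_{x+g_{t,\gamma}}$ is at most $1/(\pi t(1-\tau^2))$. For $x=0$ the measure is uniform on an ellipse of area $\pi t(1-\tau^2)$ \cite{BL}, so the bound is attained.

(2) Here $y=g_{t,\gamma}=e^{i\theta}s_1$ has no eigenvalues, and its spectrum is a segment. If $e^{-i\theta}x$ is self-adjoint up to a scalar, then $x+y$ is normal with spectrum on a line. Otherwise $x$ is not a scalar, the pair is not exceptional, and $Z=\emptyset$. Since $\mu_{x+y}$ has compact support, Theorem \ref{B}(1) shows that its density is bounded.
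\end{proof}

\end{document}
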